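# Explicit local constants of pairs for GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a non-Archimedean local field, of any characteristic and any residual characteristic $p$. We compute the Rankin–Selberg local constant of a pair of irreducible cuspidal representations of $\mathrm{GL}_{n_1}(F)$ and $\mathrm{GL}_{n_2}(F)$ from their simple types. Each type supplies a polynomial, and the constant is a Gauss sum in which each type is evaluated at the polynomial of the other. The sum runs over a vector space of dimension at most $n_1n_2$ over the residue field. When the endo-classes differ it is a quadratic Gauss sum, and so reduces to a single term times a $4p$-th root of unity.

**1.** Let $F$ be a non-Archimedean local field whose residue field has $q$ elements and characteristic $p$. Let $\psi$ be a character of $F$ of level one. The cuspidal representations of the groups $\mathrm{GL}_n(F)$ are classified by simple types [8]. The Langlands correspondence is characterized by the local constants of pairs $\varepsilon(\pi_1\times\pi_2,s,\psi)$ of [13]. To make functoriality explicit, one has to pass between these two descriptions.

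In [6], Bushnell and Henniart parametrize the totally wild cuspidal representations, for odd $p$, by a simple character and a character $\xi$ of a field $F[\beta]$. They can express the Jacquet–Langlands correspondence in these terms because it is characterized by traces, and traces can be computed from types. For the Langlands correspondence the analogous tool has been missing: the introduction to [5] names the inaccessibility of the constants of pairs as an obstacle. Here we compute these constants from the types, with no condition on $F$, on the degrees or on the ramification.

**2.** Let $\pi_i$ be an irreducible cuspidal representation of $\mathrm{GL}_{n_i}(F)$, $i=1,2$, with central character $\omega_i$. It is induced from an extended maximal simple type $\Lambda_i$, attached to an element $\beta_i$.

Suppose first that the endo-classes differ. One can choose the $\beta_i$ so that the two simple characters are the blocks of one semisimple character (5.1). Let $f_i$ be the characteristic polynomial of $\beta_i$, and let $\alpha_i$ be multiplication by $x$ on $V_i=F[x]/(f_i)$. Define $Z:V_1\to V_2$ by $x^j\mapsto x^j$, $0\le j<n_1$. Let $W_i$ be the Whittaker function given by the Bessel function of $\Lambda_i$ (2.6). The main result, 5.2 Theorem, is
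$$\varepsilon(\check\pi_1\times\pi_2,s,\psi)=\omega_1(-1)^{n_2}\,|\mathrm{Res}(f_1,f_2)|^{\frac12-s}\,\psi(n_1\operatorname{tr}\alpha_2-n_2\operatorname{tr}\alpha_1)\;\mathfrak G,\tag{A}$$
where
$$\mathfrak G=|\mathcal X|^{-\frac12}\sum_{X}W_1\big((1-XZ)f_2(\alpha_1)\big)\,W_2\big(f_1(\alpha_2)^{-1}(1-ZX)^{-1}\big)\,\psi\big(\operatorname{tr}(\alpha_1XZ)-\operatorname{tr}(\alpha_2ZX)\big).$$
Here $\mathcal X$ is an explicit subquotient of $\mathrm{Hom}_F(V_2,V_1)$ killed by $\mathfrak p_F$, and $X$ ranges over its elements with $|\det(1-XZ)|=1$. Often $\mathcal X=0$.

With a different choice of $f_2$, formula (A) also holds when the endo-classes coincide. The only pairs left out are those in which $\pi_2$ is an unramified twist of $\pi_1$, and for them the constant is known [4], [7].

For distinct endo-classes, $\mathfrak G$ is a quadratic Gauss sum. The trace of $\Lambda_i$ defines a homomorphism $[\Lambda_i]$ from $F[\beta_i]^\times$ to the unit circle modulo $4p$-th roots of unity; in the setting of [6] it is $\xi$. For unitary $\pi_i$ we obtain (6.3 Theorem)
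$$\varepsilon(\check\pi_1\times\pi_2,\tfrac12,\psi)\equiv\frac{[\Lambda_1]\big(f_2(\beta_1)\big)}{[\Lambda_2]\big(f_1(\beta_2)\big)}\;\psi(n_1\operatorname{tr}\beta_2-n_2\operatorname{tr}\beta_1)\pmod{\boldsymbol\mu_{4p}}.\tag{B}$$
Through the Langlands correspondence, these are also formulas for the Langlands–Deligne constant of a tensor product of irreducible representations of the Weil group.

**3.** For $n_2=1$, the constant is a non-abelian congruence Gauss sum [1]. For general pairs, the conductor was found in [7]. Paškūnas and Stevens [20] treat pairs of equal degree containing the same simple character; see also [15]. Jo and Krishnamurthy [14] treat pairs with the same endo-class by evaluating Shahidi's local coefficient on a cover. Level zero is dealt with in [25], and essentially tame pairs can be reached from the Galois side. For wild representations of distinct endo-classes, we know only of computations for particular families, most recently [17].

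We too evaluate a local coefficient on a cover. The new ingredient is the choice of Whittaker datum: we take the flag, by degree, of $F[x]/(f_1f_2)$. Sections 1 and 2 show that simple characters are compatible with every flag of this kind. The existence of such an explicit flag is a point left open in [3] and [20]. Section 3 studies the off-diagonal blocks, and section 4 contains the calculation. Section 5 applies it to types, and section 6 evaluates the sum.

Several ideas come from elsewhere. The norms of 2.4 are MacLane's augmented valuations [18]. The averaging in 5.2 is a relative version of Howe's construction of Whittaker vectors. The role of disjoint spectra and resultants is suggested by the orbit method of [19].

## 1. Norms and simple characters

We rewrite the groups of [8] in terms of norms, and deduce a naturality property of simple characters.

**1.1.** Extend the normalized absolute value of $F$ to an algebraic closure. Vector spaces are finite-dimensional. Norms are ultrametric, with nonzero values in $q^{\mathbb Q}$, so a norm amounts to a lattice sequence up to re-indexing. Spaces of linear maps carry the operator norm. Any two norms on a space have a common orthogonal basis.

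A *similitude of ratio $c$* is a linear isomorphism that multiplies all norms by $c$. An endomorphism of norm at most $c$, whose eigenvalues all have absolute value $c$, is such a similitude, as one sees from its determinant. We write $\psi_a(g)=\psi(\operatorname{tr}a(g-1))$ and $[a,x]=ax-xa$.

Call $\gamma$ *simple* if $\gamma=0$, or if $(0,\gamma)$ is a simple pair in the sense of [2]. Put $E=F[\gamma]$ and $R_0(\gamma)=|\varpi_E|^{k_0}$, where $k_0$ is the critical exponent of $\gamma$ on the chain of ideals of $E$. By convention, $R_0(\gamma)=|\gamma|$ for $\gamma\in F^\times$, and $R_0(0)=\infty$. Thus $R_0(\gamma)>1$.

Let $x$ be an $F$-linear map between normed $E$-spaces. The definition of $k_0$ [8, 1.4], applied to each block in orthogonal $E$-bases, gives an $E$-linear map $x_0$ with
$$\|x-x_0\|\le R_0(\gamma)^{-1}\|[\gamma,x]\|.\tag{1.1.1}$$

If $\gamma\ne0$, then on any normed $E$-space it has an *approximation* $\gamma_1$. This is a simple endomorphism such that the norm is an $F[\gamma_1]$-norm and $\|\gamma-\gamma_1\|\le R_0(\gamma)<R_0(\gamma_1)$. We take $\gamma_1=0$ if $\gamma$ is minimal. Otherwise $\gamma_1$ has smaller degree than $\gamma$ ([8, 2.4.1], [21, §1]).

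**1.2.** Fix a simple $\gamma$ and $R\in q^{\mathbb Q}$ with $1\le R<R_0=R_0(\gamma)$. Let $V$ be a normed $E$-space, and put $A=\mathrm{End}_FV$, $B=\mathrm{End}_EV$. Call $\alpha\in A$ *admissible* if $\|\alpha-\gamma\|\le R$. The norm
$$\|x\|'=\max\big(\|[\alpha,x]\|,\,R\|x\|\big),\qquad x\in A,$$
is the same for all admissible $\alpha$.

Let $\nu$ be the largest norm on $A$ with $\nu(x)\le(\|x\|\,\|x\|')^{1/2}$. A common orthogonal basis for $\|\cdot\|$ and $\|\cdot\|'$ is orthogonal for $\nu$, and equality holds on its members. Set
$$\mathfrak H=\{\nu<1\},\qquad \mathfrak J=\{\nu\le1\},\qquad \mathfrak M=\{a\in A:\|a\|\le1,\ \|[\gamma,a]\|\le R\}.$$
The lattice $\mathfrak M$ is a ring. We have $\|xy\|'\le\max(\|x\|'\|y\|,\|x\|\,\|y\|')$ and $\operatorname{tr}([\alpha,x]y)=-\operatorname{tr}(x[\alpha,y])$. Expanding $x$ and $y$ in the common basis, we deduce
$$\begin{gathered}R^{1/2}\|x\|\le\nu(x),\qquad \nu(xy)\le R^{-1/2}\nu(x)\nu(y),\qquad|\operatorname{tr}([\alpha,x]y)|\le\nu(x)\nu(y),\\ \nu(ax)\le\nu(x),\quad\nu(xa)\le\nu(x)\qquad(a\in\mathfrak M).\end{gathered}\tag{1.2.1}$$

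**Lemma.** *Let $L$ be a lattice sequence defining the norm, of period $e$ such that $R=q^{m/e}$ with $m\in\mathbb Z$. Then $\mathfrak H=\mathfrak H^{[m/2]+1}(\gamma,L)$ and $\mathfrak J=\mathfrak J^{[(m+1)/2]}(\gamma,L)$.*

*Proof.* If $\gamma=0$, then $\nu=R^{1/2}\|\cdot\|$ and both sides are terms of the standard filtration. Otherwise, write $A=B\oplus B'$, orthogonally for $\|\cdot\|$. By (1.1.1),
$$\|x_0+x'\|'=\max(R\|x_0\|,\|[\gamma,x']\|),\qquad x_0\in B,\ x'\in B'.$$
This remains true for $R=R_0$. So the sum is $\nu$-orthogonal, and $\nu|B'$ does not depend on $R\le R_0$. At $R=R_0$, the elements $\gamma$ and $\gamma_1$ define the same $\nu$. Hence
$$\mathfrak H(\gamma,R)=\{x\in B:\|x\|<R^{-1/2}\}+\mathfrak H(\gamma_1,R_0),\tag{1.2.2}$$
and likewise for $\mathfrak J$, with a weak inequality. This is the recursion that defines the lattices in [8, 3.1] and [24, 3.2]. ∎

Put $H=1+\mathfrak H$. Put $J=1+\mathfrak J$ if $R>1$, and $J=\mathfrak J^\times$ if $R=1$. An orthogonal $E$-decomposition of $V$ splits $\mathfrak H$ and $\mathfrak J$ into blocks. It therefore gives Iwahori decompositions of $H$ and, when $R>1$, of $J$.

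**1.3.** Fix a family $\vartheta=(\vartheta_V)$ of simple characters for $\gamma$, one for each normed $E$-space and related by transfer. We restrict them to the groups $H$. For $\gamma=0$ they are trivial. We use the following facts, from [8, 3.2, 3.3] and [2, §10]. For lattice sequences see [10, §5], [21, §2] and [24, §3].

**(S1)** The family is invariant under $E$-linear similitudes. For an orthogonal $E$-decomposition $V=\bigoplus V_j$, the character $\vartheta_V$ is trivial on the unipotent Iwahori factors of $H$. On the Levi factor it is $\bigotimes\vartheta_{V_j}$.

**(S2)** Let $\gamma'$ be a conjugate of $\gamma$ by an isometry, with $\|\gamma'-\gamma\|\le R$. Then $\vartheta_V\psi_{\gamma'-\gamma}$ is the restriction to $H$ of a simple character for $\gamma'$. Similarly, on $H(\gamma_1,R_0)$, the function $\vartheta_V\psi_{\gamma_1-\gamma}$ is the restriction of a simple character for $\gamma_1$.

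**(S3)** The character $\vartheta_V$ is normalized by $J$ and intertwined by $B^\times$. An element that intertwines its restriction to $\{h\in H:\|h-1\|<R^{-1}\}$ lies in $J\,\mathfrak M^\times B^\times\mathfrak M^\times J$.

Define a function $\Xi=\vartheta_V\psi_\gamma^{-1}$ on $H$. For admissible $\alpha$, the function
$$\vartheta_\alpha=\Xi\,\psi_\alpha=\vartheta_V\,\psi_{\alpha-\gamma}$$
is a character of $H$. By (S3) and the trace inequality in (1.2.1), the group $J$ normalizes both $\Xi$ and $\vartheta_\alpha$.

**1.4. Proposition.** *Let $g:V\to V'$ be an $F$-linear similitude of normed $E$-spaces, with $\|g^{-1}\gamma g-\gamma\|\le R$. Conjugation by $g$ carries $\nu$, $H$, $J$ and $\Xi$ for $V$ to the same objects for $V'$.*

*Proof.* Only the assertion about $\Xi$ needs proof. We may assume that $g$ is an isometry. On the orthogonal sum $V\oplus V'$, the matrix $\left(\begin{smallmatrix}0&-g^{-1}\\ g&0\end{smallmatrix}\right)$ is a product of three block unipotent elements of $\mathfrak M^\times$. By (S1), it suffices to show that such an element $u$ preserves the function $\Xi$ of $V\oplus V'$.

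By (S2), the function $h\mapsto\Xi(uhu^{-1})\psi_\gamma(h)$ is the restriction of a simple character for $\gamma$. If $h$ is block diagonal, then $uhu^{-1}$ is block triangular with diagonal $h$, so $\Xi(uhu^{-1})=\Xi(h)$. This simple character therefore agrees with $\vartheta$ on the Levi factor. By (S1), the two agree on $H$. ∎

We draw two conclusions. First, $H$, $J$ and $\vartheta_\alpha$ depend only on the norm and on $\alpha$: they do not change if the $E$-structure is replaced by another for which $\alpha$ is admissible. Second, *a similitude that commutes with $\alpha$ normalizes $H$, $J$ and $\vartheta_\alpha$.*

## 2. Cyclic vectors

We keep $\gamma$, $R$ and $\vartheta$. Let $\varphi$ be the minimal polynomial of $\gamma$, and let $d$ be its degree.

**2.1.** Define an $F$-linear form $\ell$ on $E$ by $\ell(\gamma^{d-1})=1$ and $\ell(\gamma^i)=0$ for $0\le i<d-1$. Then $\|\ell\|\in|E^\times|$. Put
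$$S=R/\|\ell\|.$$
Let $(e_i)$ be an orthogonal $F$-basis of $E$, and let $(e_i^*)$ be its dual basis for the form $\ell(ab)$. Thus $|e_i||e_i^*|=\|\ell\|^{-1}$. For an $F$-linear map $x$ between normed $E$-spaces, set $\partial x=\sum_i e_i^*xe_i$.

The map $\partial x$ is $E$-linear, and $\|\partial x\|\le\|x\|/\|\ell\|$. The operation $\partial$ commutes with composition by $E$-linear maps, so it kills $[\gamma,x]$. For the map $v\otimes\ell:E\to V$, $a\mapsto\ell(a)v$, we have $\partial(v\otimes\ell)(1)=v$. On $A$, the operation $\partial$ is a $(B,B)$-bimodule map to $B$. It is therefore a tame corestriction [8, 1.3] multiplied by an element of $E$ of absolute value $\|\ell\|^{-1}$.

**Lemma.** *Let $\alpha$ be admissible and put $b=\partial(\alpha-\gamma)$, so that $\|b\|\le S$.*

1. *If $h\in F[x]$ is nonzero, of degree less than $d$, then $\|h(\alpha)-h(\gamma)\|<|h(\gamma)|$.*
2. *We have $\|\varphi(\alpha)-b\|<S$.*

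*Proof.* Put $c=\alpha-\gamma$ and take a nonzero $v\in V$. Define $\iota,\iota_0:E\to V$ by $\iota(h(\gamma))=h(\alpha)v$, for $\deg h<d$, and $\iota_0(a)=av$. Then
$$[\gamma,\iota]=\varphi(\alpha)v\otimes\ell-c\iota.$$
Applying $\partial$ gives $\varphi(\alpha)v=\partial(c\iota)(1)$. It follows that $\|[\gamma,\iota]\|\le R\|\iota\|$.

By (1.1.1), there is an $E$-linear $\iota'$ with $\|\iota-\iota'\|<\|\iota\|$. Since $\iota(1)=\iota_0(1)$, we have $\|\iota'-\iota_0\|\le\|\iota'-\iota\|$. Hence $\|\iota-\iota_0\|<\|\iota\|=\|v\|$, which is (1). Finally, $\varphi(\alpha)v-bv=\partial(c(\iota-\iota_0))(1)$, which gives (2). ∎

The *spectrum* of $\alpha$ is the set of eigenvalues of $b$ over $E$, taken in $\{|y|\le S\}/\{|y|<S\}$. It does not depend on the $E$-structure used. For, by the lemma, two $E$-structures for which $\alpha$ is admissible agree to leading order. They have the same orthogonal bases, and in such a basis the two matrices $b$ agree to leading order.

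**2.2. Lemma.** *Let $\alpha$ be admissible, with cyclic vector $v$, and let $k=\dim_EV$. One can change the $E$-structure, keeping the norm and the admissibility of $\alpha$, so that $V$ has an orthogonal $E$-basis $v_0=v,v_1,\dots,v_{k-1}$ with the following properties.*

1. *$v_j=p_j(\alpha)v$, where $p_j$ is monic of degree $jd$.*
2. *$\gamma^iv_j=\alpha^iv_j$ for $0\le i<d$. Consequently, $(\alpha-\gamma)(av_j)=\ell(a)\,\varphi(\alpha)v_j$ for $a\in E$.*

*Proof.* Let $v_j$ have least norm among the vectors of the form in (1). Suppose that $v_0,\dots,v_{j-1}$ are orthogonal over $E$. On their $E$-span, define $g$ by $h(\gamma)v_l\mapsto h(\alpha)v_l$, for $\deg h<d$. By 2.1 Lemma, $\|gy-y\|<\|y\|$ for $y\neq0$.

If $\|v_j+y\|<\|v_j\|$ for some $y$ in this span, then also $\|v_j+gy\|<\|v_j\|$. This contradicts the choice of $v_j$. So $v_j$ is orthogonal to the span.

We end with an orthogonal basis and an isometry $g$ of $V$. Replace $\gamma$ by $g\gamma g^{-1}$. Then (2) holds, and it gives $\|\alpha-\gamma\|\le\|\ell\|S=R$. ∎

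**2.3.** Let $U$ be the maximal unipotent subgroup defined by the flag $\langle v,\alpha v,\dots,\alpha^iv\rangle$, $i\ge 0$. Take any basis obtained by applying to $v$ monic polynomials in $\alpha$ of degrees $0,1,2,\dots$. In this basis, $\psi_\alpha|U$ is the standard nondegenerate character $u\mapsto\psi(\sum u_{i,i+1})$.

**Proposition.** *Let $\alpha$ be admissible, with cyclic vector $v$. Then $\vartheta_\alpha=\psi_\alpha$ on $U\cap H$.*

*Proof.* We show that $\Xi=1$ on $U\cap H$, by induction on $d$. By 1.4, we may use the $E$-structure of 2.2. The flag is then defined by the vectors $\gamma^iv_j$, ordered by $jd+i$. By (S1), we are reduced to the case $V=E$, $\alpha=\gamma$, $v=1$.

If $d=1$, then $U$ is trivial. Otherwise, use (1.2.2) to write $u\in U\cap H$ as $1+y+z$, with $y\in E$ and $z\in\mathfrak H(\gamma_1,R_0)$. Since $u$ fixes the vector $1$, we have $|y|=|z(1)|<R_0^{-1/2}$. As $y$ commutes with $\gamma$, it lies in $\mathfrak H(\gamma_1,R_0)$. So $u\in H(\gamma_1,R_0)$.

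By (S2), the restriction of $\Xi$ to this group is the function $\Xi$ of a simple character for $\gamma_1$. The operator $\gamma$ is admissible for $(\gamma_1,R_0)$, with cyclic vector $1$. The inductive hypothesis gives $\Xi(u)=1$. ∎

**2.4.** Call a polynomial *standard* if it has the form
$$f=\varphi^k+\sum_{j<k}a_j\varphi^j,\qquad\deg a_j<d,\quad|a_j(\gamma)|\le S^{k-j}.$$
Let $V_f=F[x]/(f)$, and let $\alpha$ be multiplication by $x$. The *standard norm* on $V_f$ is
$$\Big\|\sum_{j<k}h_j\varphi^j\Big\|=\max_j|h_j(\gamma)|\,S^j,\qquad\deg h_j<d.$$
Make $V_f$ an $E$-space by taking the $h_j(\gamma)$ as coordinates. The formula of 2.2 Lemma (2) holds with $v_j=\varphi^j$. So $\alpha$ is admissible, and $b$ is the companion matrix of $f^\flat(Y)=Y^k+\sum a_j(\gamma)Y^j$.

By 2.1 Lemma, any admissible $\alpha'$, on any space, satisfies
$$\|h(\alpha')\|\le\|h\|\quad(\deg h<kd),\qquad\|f(\alpha')-f^\flat(b')\|<S^k,\tag{2.4.1}$$
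where $b'=\partial(\alpha'-\gamma)$. Let $\ell_f(h)$ be the coefficient of $x^{kd-1}$ in $h\in V_f$. Then $\|\ell_f\|=RS^{-k}$.

**Lemma.** *For $h\in V_f$, the linear form $h'\mapsto\ell_f(hh')$ has norm $RS^{-k}\|h\|$.*

*Proof.* The upper bound follows from (2.4.1). Let $h=\sum h_j\varphi^j\ne0$, and take the largest $j$ with $|h_j(\gamma)|S^j=\|h\|$. Put $h'=a\varphi^{k-1-j}$, with $a\neq 0$ of degree less than $d$. By 2.1 Lemma, $\ell_f(hh')$ differs from $\ell(a(\gamma)h_j(\gamma))$ by less than $\|\ell\|\,|a(\gamma)h_j(\gamma)|=\|\ell_f\|\,\|h\|\,\|h'\|$. Now choose $a$ so that $\ell$ attains its norm at $a(\gamma)h_j(\gamma)$. ∎

**2.5.** We compare an arbitrary norm with the standard one.

**Proposition.** *Suppose that $F[x]/(f)$ is a normed $E$-space, with norm $\|\cdot\|_0$ and groups $H_0$, $J_0$, and that $\alpha=x$ is admissible. Then $f$ is standard, and $\alpha$ has the same spectrum for $\|\cdot\|_0$ as for the standard norm. There is a parabolic subgroup $Q$ such that the groups $H$, $J$ of the standard norm satisfy:*

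1. *$H=(H\cap U)(H\cap Q)$ and $H\cap Q\subset H_0$, and the two characters $\vartheta_\alpha$ agree on $H\cap Q$;*
2. *if $R>1$, then $J=(J\cap U)(J\cap Q)$ and $J\cap Q\subset J_0$.*

*Proof.* Apply 2.2 Lemma to $\|\cdot\|_0$ and $v=1$. With $v_k=0$, we have
$$\varphi(\alpha)v_j=v_{j+1}+\sum_{l\le j}b_{lj}v_l,\qquad b_{lj}\in E,$$
and each term has norm at most $S\|v_j\|_0$. So $c_j=S^j/\|v_j\|_0$ is non-decreasing in $j$.

Multiply the norm on $Ev_j$ by $c_j$, keeping the lines orthogonal. In the new norm, $\|v_j\|=S^j$ and $\|\varphi(\alpha)v_j\|\le S^{j+1}$. So $\alpha$ is still admissible, and $b$ has not changed.

The vector $\varphi^j$ has norm at most $S^j$ and lies in $v_j+\sum_{l<j}Ev_l$. The $\varphi^j$, $j<k$, therefore form an orthogonal $E$-basis. By 2.1 Lemma (1), the new norm is given by the formula of 2.4. The bound $\|\varphi^k\|\le S^k$ says that $f$ is standard.

Let $Q$ be the stabilizer of the spaces $\sum_{l\ge j}Ev_l$. The opposite unipotent radical lies in $U$. On $\mathrm{Hom}_F(Ev_j,Ev_l)$, the norm $\nu$ has been multiplied by $c_l/c_j$, and this is at least $1$ for $l\ge j$. The remaining assertions follow from the Iwahori decompositions and (S1). ∎

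**2.6.** Let $\pi$ be an irreducible cuspidal representation of $\mathrm{GL}_n(F)$, induced from an extended maximal simple type $(\mathbf J,\Lambda)$. Let $\theta$ be its simple character, attached to $\beta$; in level zero, $\beta=0$. Write $H^1\subset J^1\subset J^0\subset\mathbf J$ for the usual groups.

Apply the foregoing with $(\gamma,R)=(\beta,1)$, and let $f$ be any standard polynomial of degree $n$. Here $S\in|E^\times|$, so $V_f$ has an orthonormal $E$-basis. We may therefore realize the type on $V_f$, with $H^1=H$, $J^0=J$ and $\theta=\vartheta_\alpha$. The normalizer of $\theta$ is $\mathbf J$. By 1.4, *a similitude of $V_f$ that commutes with $\alpha$ lies in $\mathbf J$.*

**Proposition.** *The character $\psi_\alpha$ of $U\cap\mathbf J$ occurs exactly once in $\Lambda$. The image of $U\cap J^1$ in $J^1/H^1$ is Lagrangian. The Whittaker model of $\pi$ relative to $(U,\psi_\alpha)$ contains the function $W_\Lambda$, supported in $U\mathbf J$, given by*
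$$W_\Lambda(ug)=\psi_\alpha(u)\int_{U\cap\mathbf J}\psi_\alpha(u')^{-1}\operatorname{tr}\Lambda(gu')\,du',\qquad u\in U,\ g\in\mathbf J,\tag{2.6.1}$$
*where the measure has total mass one.*

*Proof.* Write $\Lambda|J^0=\kappa\otimes\sigma$, where $\kappa$ is a $\beta$-extension and $\sigma$ is a cuspidal representation of $J^0/J^1$. The character $\psi_\beta$ of $U$ is trivial on the unipotent radical attached to the $E$-flag of the $\varphi^j$. By 2.3, it agrees with $\theta$ on $U\cap H^1$. Under these conditions, [20, Theorem 2.6] says that $\kappa|(U\cap J^0)J^1$ is induced from the character $\psi_\beta\theta$ of $(U\cap J^0)H^1$. This gives the Lagrangian property.

For $u\in U\cap B$, we have $\psi_{\alpha-\beta}(u)=\psi(\sum_j\ell(u_{j,j+1}))$. So $\psi_{\alpha-\beta}|U\cap J^0$ is inflated from a nondegenerate character of a maximal unipotent subgroup of $J^0/J^1$. That character occurs in $\sigma$, and hence $\psi_\alpha$ occurs in $\Lambda$.

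Integration over $U$ embeds $\mathrm{Hom}_{U\cap\mathbf J}(\Lambda,\psi_\alpha)$ in the one-dimensional space $\mathrm{Hom}_U(\pi,\psi_\alpha)$, as in [3, §1]. This gives multiplicity one, and (2.6.1) is the Whittaker function of the $\psi_\alpha$-eigenvector in $\Lambda$. ∎

## 3. Separated pairs

We return to general $(\gamma,R,\vartheta)$. Let $f_1,f_2$ be standard polynomials, of degrees $n_i=k_id$. Write $V_i=V_{f_i}$, with operator $\alpha_i$ and groups $H_i$, $J_i$, $U_i$. We assume that the pair is *separated*, meaning that $\alpha_1$ and $\alpha_2$ have disjoint spectra.

Let $V=V_1\oplus V_2$ be the orthogonal sum, and put $\alpha=\alpha_1\oplus\alpha_2$. Write $A_{ij}=\mathrm{Hom}_F(V_j,V_i)$, and let $\mathfrak H_{ij}$, $\mathfrak J_{ij}$ be the corresponding blocks. Set
$$\mathcal X=\mathfrak J_{12}/\mathfrak H_{12},\qquad t_1=f_2(\alpha_1),\qquad t_2=f_1(\alpha_2),\qquad\Delta=|\mathrm{Res}(f_1,f_2)|=|\det t_i|.$$
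We use the bases $(x^j)$ of the $V_i$, and the $\psi$-self-dual measure on matrix entries.

**3.1. Lemma.** *For $X$ in $A_{12}$ or $A_{21}$, we have $\|[\alpha,X]\|\ge R\|X\|$. In particular, $\Delta\neq0$.*

*Proof.* Suppose that $X\in A_{12}$ violates the inequality. Then $\|[\gamma,X]\|\le R\|X\|$. By (1.1.1), there is an $E$-linear $X_0$ with $\|X-X_0\|<\|X\|$. Applying $\partial$ to $[\alpha,X]$ gives $\|b_1X_0-X_0b_2\|<S\|X_0\|$.

However, the operator $X_0\mapsto b_1X_0-X_0b_2$ has norm at most $S$, and all its eigenvalues have absolute value $S$. It is thus a similitude of ratio $S$, a contradiction. The other block is treated in the same way. ∎

On these two blocks, therefore, $\|X\|'=\|[\alpha,X]\|$. Consider the pairing $\operatorname{tr}([\alpha,X]Y)$ of $A_{12}$ with $A_{21}$. It makes $\|\cdot\|$ on either block dual to $\|\cdot\|'$ on the other. So $\nu$ is self-dual:
$$\nu(X)=\sup_{0\ne Y\in A_{21}}|\operatorname{tr}([\alpha,X]Y)|/\nu(Y).\tag{3.1.1}$$
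Hence $[\alpha,\mathfrak J_{12}]$ is the annihilator of $\mathfrak H_{21}$ under $\psi\circ\operatorname{tr}$. The map $[\alpha,\cdot]$ has modulus $\Delta$ on $A_{12}$, so
$$\operatorname{vol}(\mathfrak J_{12})\operatorname{vol}(\mathfrak H_{21})=\Delta^{-1}.\tag{3.1.2}$$

**3.2.** Define $Z\in A_{21}$ by $x^j\mapsto x^j$ for $j<n_1$. Define $Z'\in A_{12}$ by $x^j\mapsto x^j$ for $j<n_2$.

**Proposition.**

1. *If $\alpha'$ is admissible, with spectrum disjoint from that of $\alpha_2$, then $f_2(\alpha')$ is a similitude of ratio $S^{k_2}$. In particular, $t_1$ has ratio $S^{k_2}$. Likewise $t_2$ has ratio $S^{k_1}$.*
2. *The maps $Z$ and $Z'$ lie in $\mathfrak M$.*
3. *$\operatorname{vol}(\mathfrak H_{12})=|\mathcal X|^{-1/2}\Delta^{(n_2-n_1-1)/2}$.*

*Proof.* The operator $f_2^\flat(b')$ has norm at most $S^{k_2}$, and its eigenvalues have absolute value $S^{k_2}$. So (1) follows from (2.4.1).

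The same estimates give $\|Z\|\le1$. The map $[\alpha,Z]$ sends $h$ to $\ell_{f_1}(h)f_1\in V_2$, so its norm is at most $RS^{-k_1}S^{k_1}=R$. The case of $Z'$ is symmetric.

For (3), let $X\mapsto{}^tX$ be transposition for the forms $\ell_{f_i}(hh')$. Their Gram matrices have determinant $\pm1$, so transposition preserves measure. The $\alpha_i$ are symmetric, and 2.4 Lemma gives $\|{}^tX\|=S^{k_2-k_1}\|X\|$ for $X\in A_{12}$. By (1), the map $X\mapsto t_2\,{}^tX\,t_1^{-1}$ preserves $\|\cdot\|$ and $\|\cdot\|'$. It therefore carries $\mathfrak H_{12}$ onto $\mathfrak H_{21}$, whence $\operatorname{vol}(\mathfrak H_{21})=\Delta^{n_1-n_2}\operatorname{vol}(\mathfrak H_{12})$. Now use (3.1.2). ∎

**3.3. Proposition.** *Suppose that $R>1$, and let $X\in A_{12}$.*

1. *If $1+X$ intertwines $\vartheta_\alpha$, then $X\in\mathfrak J_{12}$.*
2. *If $X$ is an isomorphism, it does not intertwine $\vartheta_{\alpha_2}$ with $\vartheta_{\alpha_1}$.*

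*Proof.* Let $g$ intertwine $\vartheta_\alpha$. By (S3), $g\in J\mathfrak M^\times B^\times\mathfrak M^\times J$. The groups $J$ and $\mathfrak M^\times$ preserve $\Xi$, by 1.3 and 1.4, while $B^\times$ intertwines it. So $g$ intertwines the function $\Xi$, and hence also $\psi_\alpha|H$. By duality,
$$(\alpha+\delta)g=g(\alpha+\delta')\tag{3.3.1}$$
for some $\delta,\delta'$ in the annihilator of $\mathfrak H$. An element $\delta$ of this annihilator satisfies $|\operatorname{tr}(\delta y)|\le\nu(y)$ for all $y\in A$.

For $g=1+X$, the $(1,2)$ block of (3.3.1) reads
$$[\alpha,X]=\delta'_{12}-\delta_{12}+X\delta'_{22}-\delta_{11}X.$$
By (3.1.1) and (1.2.1), $\nu(X)\le\max(1,R^{-1/2}\nu(X))$. This proves (1).

If (2) fails, then $g=\left(\begin{smallmatrix}0&X\\X^{-1}&0\end{smallmatrix}\right)$ intertwines $\vartheta_\alpha$, by (S1). The same block now reads $[\alpha,X]=X\delta'_{22}-\delta_{11}X$. This gives $\nu(X)\le R^{-1/2}\nu(X)$, which is impossible. ∎

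## 4. The local coefficient

We keep the notation of section 3. Let $\pi_i$ be an irreducible cuspidal representation of $\mathrm{Aut}_FV_i$, and suppose that $\pi_2$ is not an unramified twist of $\pi_1$. The $L$-functions of the pair are then trivial, and $\varepsilon(s)=\varepsilon(\check\pi_1\times\pi_2,s,\psi)$ is a monomial in $q^{-s}$.

**4.1.** Let $M$ be the block diagonal subgroup of $G=\mathrm{Aut}_FV$. Put $N=1+A_{12}$, $\bar N=1+A_{21}$, $P=MN$ and $\bar P=M\bar N$. Let $I$ and $\bar I$ be obtained from $\pi=\pi_1\otimes\pi_2$ by normalized induction from $P$ and $\bar P$. The intertwining operator $\mathcal A:I\to\bar I$ is the analytic continuation of
$$\mathcal A\Phi(g)=\int_{\bar N}\Phi(\bar ng)\,d\bar n.$$
It has no poles, by our hypothesis. Define $\bar{\mathcal A}:\bar I\to I$ similarly.

Let $\lambda_i$ be a nonzero $(U_i,\psi_{\alpha_i})$-Whittaker functional on $\pi_i$, and put $\lambda=\lambda_1\otimes\lambda_2$. Let $U_0$ be the upper unitriangular subgroup of $G$, and let $\chi_0(u)=\psi(\sum u_{i,i+1})$. Put $w=\left(\begin{smallmatrix}0&1_{n_1}\\1_{n_2}&0\end{smallmatrix}\right)$. The Jacquet integrals
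$$\Omega(\Phi)=\int_{\bar N}\lambda(\Phi(\bar nw))\,\chi_0(w^{-1}\bar nw)^{-1}d\bar n,\qquad\bar\Omega(\bar\Phi)=\int_N\lambda(\bar\Phi(n))\,\chi_0(n)^{-1}dn$$
define $(U_0,\chi_0)$-Whittaker functionals on $I$ and $\bar I$.

Shahidi's theorem ([22, Theorem 5.1]; see also [12] in positive characteristic) states that
$$\Omega=\omega_2(-1)^{n_1}\,\varepsilon(\pi_1\times\check\pi_2,0,\psi)\;\bar\Omega\circ\mathcal A.$$
Since $\varepsilon(\pi_1\times\check\pi_2,s,\psi)\,\varepsilon(1-s)=\omega_1(-1)^{n_2}\omega_2(-1)^{n_1}$, this can be written
$$\bar\Omega\circ\mathcal A=\omega_1(-1)^{n_2}\,\varepsilon(1)\,\Omega.\tag{4.1.1}$$
Using it again with the two representations exchanged, we get
$$\bar{\mathcal A}\circ\mathcal A=\varepsilon(1)/\varepsilon(0).\tag{4.1.2}$$

**4.2.** Assume now that $\pi_i$ contains $\vartheta_{\alpha_i}$. We define a subspace $\mathcal Y_i$ of $\pi_i$, and a representation $\tau$ of a compact open subgroup $K$ on $\mathcal Y=\mathcal Y_1\otimes\mathcal Y_2$.

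- If $R>1$, let $\mathcal Y_i$ be the $\vartheta_{\alpha_i}$-eigenspace of $H_i$. Put $K=H(1+\mathfrak J_{12})$. Let $\tau$ be the character that extends $\vartheta_\alpha$ and is trivial on $K\cap N$.
- If $R=1$, we are in the situation of 2.6, and $\mathcal Y_i$ is the space of the type $\Lambda_i$. Put $K=(1+\mathfrak H_{21})(J_1\times J_2)(1+\mathfrak J_{12})$. By [10, 7.2], the action of $J_1\times J_2$ extends to a representation $\tau$ of $K$, trivial on the unipotent factors, and $(K,\tau)$ is a $G$-cover.

In both cases, $H$ acts in $\tau$ through $\vartheta_\alpha$. The element $t_i$ stabilizes $\mathcal Y_i$, by 3.2 together with 1.4 and 2.6.

For $y\in\mathcal Y$, let $\Phi_y\in I$ and $\bar\Phi_y\in\bar I$ be the functions, supported on $PK$ and $\bar PK$ respectively, whose value at $k\in K$ is $\tau(k)y$.

**Proposition.** *We have $\mathcal A\Phi_y=\operatorname{vol}(\mathfrak H_{21})\,\bar\Phi_y$, and $\varepsilon(s)=\varepsilon(\frac12)\Delta^{\frac12-s}$.*

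*Proof.* We first show that the map from $\mathrm{Hom}_K(\tau,\bar I)$ to $\mathrm{Hom}_{K\cap M}(\tau,\bar I_N)$ is injective. For $R=1$, this is a property of covers [9, 7.9]. For $R>1$, let $e$ be the idempotent of the character $\tau$. Let $e'$ be the idempotent of a compact open subgroup $N'$ of $N$ containing $K\cap N$. By 3.3 Proposition (1),
$$e\,e'e=(N':K\cap N)^{-1}e.$$
So $e'$ kills no nonzero $\tau$-eigenvector, as required.

Up to a modulus character, the composition factors of $\bar I_N$ are $\pi_1\otimes\pi_2$ and, if $n_1=n_2$, also $\pi_2\otimes\pi_1$. The second does not contain $\tau|K\cap M$. For $R=1$, this is because the $\pi_i$ are not unramified twists of each other. For $R>1$, it follows from 3.3 Proposition (2), since two characters occurring in $\pi_2$ must intertwine.

A dimension count now shows that $\mathcal A\Phi_y=\bar\Phi_{y'}$ for some $y'\in\mathcal Y$. Evaluating at $1$ gives $y'=\operatorname{vol}(\mathfrak H_{21})y$. Finally, $\bar{\mathcal A}\bar\Phi_y(1)=\operatorname{vol}(\mathfrak J_{12})y$. The second assertion thus follows from (3.1.2) and (4.1.2). ∎

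**4.3. Theorem.** *Let $y_i\in\mathcal Y_i$ satisfy $\lambda_i(y_i)=1$, and put $W_i(g)=\lambda_i(\pi_i(g)y_i)$. Formula* (A) *holds with these functions $W_i$.*

*Proof.* Identify $V$ with $F[x]/(f_1f_2)$, and let $U$ be the unipotent group of the flag by degree. There are two evident monic bases adapted to this flag:
$$(1,\dots,x^{n_2-1},f_2,xf_2,\dots,x^{n_1-1}f_2),\qquad(1,\dots,x^{n_1-1},f_1,xf_1,\dots,x^{n_2-1}f_1).$$
In the coordinates of $V_1\oplus V_2$, their matrices are $aw$ and $\bar a$, where
$$a=\begin{pmatrix}t_1&Z'\\0&1\end{pmatrix},\qquad\bar a=\begin{pmatrix}1&0\\Z&t_2\end{pmatrix}.$$
Both $aw$ and $\bar a$ conjugate $(U_0,\chi_0)$ to $(U,\psi_\alpha)$. The element $u_0=\bar a^{-1}aw$ lies in $U_0$. Its superdiagonal entries are the differences of the subleading coefficients in the two bases, so
$$\chi_0(u_0)=\psi(n_2\operatorname{tr}\alpha_1-n_1\operatorname{tr}\alpha_2).$$
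Put $y=\pi_1(t_1)y_1\otimes y_2$. We evaluate both sides of (4.1.1) on the function $\Phi(g)=\Phi_y(g(aw)^{-1})$.

*The right-hand side.* For $Y\in A_{21}$, we have
$$a(1+Yt_1)a^{-1}=(1+Z')(1+Y)(1+Z')^{-1}=:u'(Y)\in U.$$
The element $1+Z'$ lies in $P\cap\mathfrak M^\times$, and so normalizes $H$. Hence $u'(Y)$ lies in $PK=PH$ if and only if $Y\in\mathfrak H_{21}$. In that case $u'(Y)\in U\cap H$, and 2.3 Proposition gives $\Phi_y(u'(Y))=\psi_\alpha(u'(Y))y$.

The change of variables contributes $\Delta^{n_2}$, and the modulus character at $a^{-1}$ contributes $\Delta^{-n_2/2}$. Thus
$$\Omega(\Phi)=\Delta^{n_2}\int\lambda\big(\Phi_y(a^{-1}u'(Y))\big)\psi_\alpha(u'(Y))^{-1}dY=\Delta^{n_2/2}\operatorname{vol}(\mathfrak H_{21}).$$

*The left-hand side.* We have $(aw)^{-1}=u_0^{-1}\bar a^{-1}$. For $X\in A_{12}$, put
$$u(X)=\bar a(1+Xt_2)\bar a^{-1}=(1+Z)(1+X)(1+Z)^{-1}=\begin{pmatrix}1-XZ&X\\-ZXZ&1+ZX\end{pmatrix}\in U.$$
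We use 4.2 Proposition and the corresponding change of variables. After cancelling $\operatorname{vol}(\mathfrak H_{21})$, the relation (4.1.1) becomes
$$\omega_1(-1)^{n_2}\varepsilon(1)=\chi_0(u_0)^{-1}\Delta^{\frac{n_1-n_2}2}\int_{A_{12}}\lambda\big(\pi_2(t_2)^{-1}\bar\Phi_y(u(X))\big)\,\psi_\alpha(u(X))^{-1}dX.\tag{4.3.1}$$
The map $u$ is a homomorphism and $u(\mathfrak H_{12})\subset U\cap H$. By 2.3 Proposition, the integrand is invariant under $\mathfrak H_{12}$.

The element $u(X)$ lies in $\bar PK$ if and only if $1-XZ$ is invertible and $X'=(1-XZ)^{-1}X$ lies in $\mathfrak J_{12}$. We then have
$$u(X)\in\bar N\begin{pmatrix}1-XZ&0\\0&(1-ZX)^{-1}\end{pmatrix}(1+X'),\qquad(1-XZ)^{-1}=1+X'Z.\tag{4.3.2}$$
If $R>1$, this condition is equivalent to $X\in\mathfrak J_{12}$, since $Z\in\mathfrak M$.

If $R=1$, the condition implies $|\det(1-XZ)|=q^m$ with $m\ge0$. The part with $m=0$ consists of the $X\in\mathfrak J_{12}$ with $|\det(1-XZ)|=1$. Replace $\pi_2$ by $|\det|^z\pi_2$, with $\mathrm{Re}\,z$ large, so that the integral converges absolutely. The part indexed by $m$ is multiplied by $\Delta^{-z}q^{-mz}$. By 4.2 Proposition, the left side of (4.3.1) is multiplied by $\Delta^{-z}$. So each part with $m>0$ contributes zero.

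In both cases, (4.3.2) shows that the integral is $\operatorname{vol}(\mathfrak H_{12})\,|\mathcal X|^{1/2}\,\mathfrak G$. By 3.2 Proposition (3), this gives (A) at $s=1$. The general case follows from 4.2 Proposition. ∎

## 5. The formula

Let $\pi_1,\pi_2$ be irreducible cuspidal representations of $\mathrm{GL}_{n_1}(F)$, $\mathrm{GL}_{n_2}(F)$ that are not unramified twists of each other. We write $(\mathbf J_i,\Lambda_i)$, $\theta_i$, $\beta_i$, $H^1_i$, $J^1_i$ for the data of their types, and $\|\cdot\|_0$ for the norms of the underlying lattice chains.

**5.1.** We attach to the pair a triple $(\gamma,R,\vartheta)$ and separated standard polynomials $f_1,f_2$.

*Equal endo-classes.* We may take $\beta_1=\beta_2=\gamma$, with both $\theta_i$ in one family $\vartheta$. Put $R=1$ and
$$f_1=\varphi^{k_1},\qquad f_2=\varphi^{k_2}-a_0,$$
where $k_i=n_i/d$, and $a_0$ is any polynomial of degree less than $d$ with $|a_0(\gamma)|=S^{k_2}$. These are standard and separated. We realize $\Lambda_i$ on $V_{f_i}$ as in 2.6.

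*Distinct endo-classes.* The following is a restatement of known results.

**Lemma.** *One can choose the $\beta_i$, a triple $(\gamma,R,\vartheta)$ with $R>1$, and $F[\gamma]$-structures compatible with the norms $\|\cdot\|_0$, such that:*

1. *$\beta_i$ is admissible, and $\theta_i$ restricts to $\vartheta_{\beta_i}$;*
2. *$\beta_1$ and $\beta_2$ have disjoint spectra.*

*Proof.* Every finite set of simple endo-classes is the set of endo-classes of the blocks of some semisimple character [16]. After a transfer, we obtain a semisimple stratum $[L,l,0,\beta]$, with $\beta=\beta_1\oplus\beta_2$, and a semisimple character $\theta$. Its blocks $\theta_i$ are maximal simple characters in $\mathrm{GL}_{n_i}(F)$, of the required endo-classes. Endo-equivalent maximal simple characters in one group are conjugate, so $\theta_i$ occurs in $\pi_i$.

Take a block diagonal defining sequence for the stratum [24, §3.1]. Let $[L,l,m,\gamma]$ be its first member that is simple or null, and let $R>1$ correspond to $m$. By the recursive definition of semisimple characters [24, §3.2], $\theta=\vartheta\psi_{\beta-\gamma}$ on $H^{[m/2]+1}(\gamma,L)$, for a simple character $\vartheta$. This is (1).

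The stratum $[L,l,m-1,\beta]$ is equivalent to a semisimple stratum with two blocks. The same is then true of its derived stratum at $\gamma$, and the two blocks of that stratum have coprime characteristic polynomials ([24, §3.1], [23, §6]). By the comparison of $\partial$ with a tame corestriction in 2.1, this gives (2). ∎

Take any data with these two properties. Let $f_i$ be the characteristic polynomial of $\beta_i$. It is standard for $(\beta_i,1)$, so we may realize $\Lambda_i$ on $F[x]/(f_i)$ as in 2.6.

Then $\|\alpha_i-\beta_i\|_0\le1<R$. So (1) and (2) remain true with $\alpha_i$ in place of $\beta_i$. By 2.5 Proposition, $f_1$ and $f_2$ are standard for $(\gamma,R)$, and are separated.

**5.2. Theorem.** *Let $\pi_1,\pi_2$ be irreducible cuspidal representations of $\mathrm{GL}_{n_1}(F)$, $\mathrm{GL}_{n_2}(F)$ that are not unramified twists of each other. Let $f_1,f_2$ be as in 5.1, let $\mathcal X$ be as in section 3, and let $W_i=W_{\Lambda_i}$ be given by* (2.6.1). *Then*
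$$\begin{aligned}\varepsilon(\check\pi_1\times\pi_2,s,\psi)={}&\omega_1(-1)^{n_2}\,|\mathrm{Res}(f_1,f_2)|^{\frac12-s}\,\psi(n_1\operatorname{tr}\alpha_2-n_2\operatorname{tr}\alpha_1)\,|\mathcal X|^{-\frac12}\\&\times\sum_XW_1\big((1-XZ)f_2(\alpha_1)\big)\,W_2\big(f_1(\alpha_2)^{-1}(1-ZX)^{-1}\big)\,\psi\big(\operatorname{tr}(\alpha_1XZ)-\operatorname{tr}(\alpha_2ZX)\big).\end{aligned}$$
*The sum is over the $X\in\mathcal X$ with $|\det(1-XZ)|=1$. If the endo-classes differ, this is all of $\mathcal X$.*

*Proof.* For equal endo-classes, this is 4.3 Theorem. Suppose that they differ, and drop the index $i$.

By 3.2 Proposition (1), $t$ is a similitude both for $\|\cdot\|_0$ and for the standard norm of $(\gamma,R)$. So $t$ lies in $\mathbf J$, and it also normalizes the objects $H$, $J$, $\vartheta_\alpha$ of the standard norm.

We use the notation of 2.5. The norm $\nu$ increases with $R$, so $H_0\subset H^1$ and $J_0\subset J^1$. A vector $y$ in the space of $\Lambda$ therefore transforms under $H\cap Q$ by $\vartheta_\alpha$. By 2.3 Proposition, its projection to the $\vartheta_\alpha$-eigenspace $\mathcal Y$ is the average
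$$y^\natural=\int_{H\cap U}\psi_\alpha(u)^{-1}\pi(u)y\,du.$$
In particular, $\lambda(y^\natural)=\lambda(y)$.

Let $g\in Jt^{\pm1}$. Write $g=ug'$, with $u\in J\cap U$ and $g'\in(J\cap Q)t^{\pm1}\subset\mathbf J$. Since $g'$ normalizes $\vartheta_\alpha$, it commutes with the projection. Hence
$$\lambda(\pi(g)y^\natural)=\psi_\alpha(u)\,\lambda\big((\pi(g')y)^\natural\big)=\psi_\alpha(u)\,\lambda(\pi(g')y)=\lambda(\pi(g)y).\tag{5.2.1}$$
Take for $y$ the vector with Whittaker function $W_\Lambda$. The result follows on applying 4.3 Theorem to the vectors $y_i^\natural$. ∎

## 6. Consequences

In this section the endo-classes are distinct, and the data are those of 5.1.

**6.1. Corollary.** *Put $c=\det f_1(\beta_2)$, the resultant of $f_2$ and $f_1$. If $\chi$ is a character of $F^\times$ that is trivial on $\{z:|z-1|\le R^{-1/2}\}$, then*
$$\varepsilon(\check\pi_1\times\chi\pi_2,s,\psi)=\chi(c)^{-1}\,\varepsilon(\check\pi_1\times\pi_2,s,\psi).$$

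*Proof.* The character $\chi\circ\det$ is trivial on $J_2$. So 4.3 Theorem applies to $\chi\pi_2$, with the same data and with $W_2$ multiplied by $\chi\circ\det$. ∎

For unramified $\chi$, this is a form of the conductor formula of [7]. For tame $\chi$, it identifies the twisting element of Deligne and Henniart [11], for the corresponding tensor product, with a resultant.

**6.2.** We prepare to evaluate the sum. Write $z\approx z'$ if $z/z'\in\mathbb R_{>0}\,\boldsymbol\mu_{4p}$.

Call a function $\phi$ on a group *quadratic* if it is zero, or if its support is a coset $\Sigma g$ of a subgroup and
$$(a,b)\longmapsto\frac{\phi(abg)\,\phi(g)}{\phi(ag)\,\phi(bg)}$$
is bimultiplicative on $\Sigma$. The condition does not depend on the choice of $g$ in the coset. It is preserved by products, translations and pull-back along homomorphisms. The classical evaluation of quadratic Gauss sums gives:

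**(Q1)** If the sum of a quadratic function on a finite $\mathbb F_p$-space is nonzero, then it is $\approx$ each nonzero value of the function.

Let $\Gamma_0$ be a normal subgroup of a group $\Gamma$, with quotient a finite $\mathbb F_p$-space. Let $\theta$ be a $\Gamma$-invariant character of $\Gamma_0$. Let $[\theta](a)$ be the class modulo $\approx$ of a $p$-th root of $\theta(a^p)$. This is a homomorphism on $\Gamma$. If a character of a subgroup agrees with $\theta$ where both are defined, then its class is the restriction of $[\theta]$. We need two further remarks.

**(Q2)** If $\phi$ is quadratic and transforms under $\Gamma_0$ by $\theta$, then $\phi(ag)\approx[\theta](a)\phi(g)$ whenever both values are nonzero. Indeed, expanding $\phi(a^pg)$ gives $(\phi(ag)/\phi(g))^p=\pm\theta(a^p)$.

**(Q3)** Let $\Gamma=L\Gamma'$, for subgroups $L\supset\Gamma_0$ and $\Gamma'$. Suppose that $\phi$ transforms on the left under $L$ by a character extending $\theta$, and that $\phi|\Gamma'$ is quadratic. Then $\phi$ is quadratic. Indeed, its support is $L\Sigma g$, and the ratio at $(la,l'a')$ is the ratio at $(a,a')$ multiplied by the value of $\theta$ on the commutator of $a$ and $l'$.

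**Lemma.** *Let $(\mathbf J,\Lambda)$ be a unitary type, realized as in 2.6.*

1. *There is a unique homomorphism $[\Lambda]:F[\beta]^\times J^1\to\mathbb C^\times/{\approx}$ that extends $[\theta]$ and satisfies $\operatorname{tr}\Lambda(g)\approx[\Lambda](g)$ whenever the trace is nonzero.*
2. *For $g\in F[\beta]^\times J^1$, the function $j\mapsto W_\Lambda(jg)$ is quadratic on $J^1$. The value $W_\Lambda(g)$ is either zero or $\approx[\Lambda](g)$.*

*Proof.* On $F[\beta]^\times J^1$, the representation $\Lambda$ is a multiple of an extension $\rho$ of the Heisenberg representation of $J^1$. The $\theta$-equivariant functions on $J^1g$ that are invariant under $J^1$-conjugation form a line. So $\operatorname{tr}\rho|J^1g$ is supported on a single conjugacy class modulo $H^1$.

Take $g$ in this class, and put $k^*=kgk^{-1}g^{-1}$ for $k\in J^1$. The function $j\mapsto\operatorname{tr}\rho(jg)$ is supported on the elements $hk^*$, $h\in H^1$, where its value is $\theta(h)\operatorname{tr}\rho(g)$. The elements $k^*l^*$ and $(kl)^*$ differ by a commutator, on which $\theta$ is bimultiplicative in $(k,l)$. The function is therefore quadratic.

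By (Q2), we may define $[\Lambda](g)$ as the class of $[\theta](j)^{-1}\operatorname{tr}\rho(jg)$, for any $j\in J^1$ at which the trace is nonzero. By Schur orthogonality, $\operatorname{tr}\rho(gg')$ is a positive multiple of
$$\sum_{j\in J^1/H^1}\operatorname{tr}\rho(gj)\operatorname{tr}\rho(j^{-1}g').$$
So (Q1) shows that $[\Lambda]$ is multiplicative. This proves (1).

Let $L/H^1$ be Lagrangian, and let $y$ be a unit eigenvector for $L$ in $\rho$, with character $\chi$. The coefficient $\langle\rho(g)y,y\rangle$ is the average of $\chi(l)^{-1}\operatorname{tr}\rho(lg)$ over $L/H^1$. By (Q1),
$$\langle\rho(g)y,y\rangle=0\quad\text{or}\quad\langle\rho(g)y,y\rangle\approx[\Lambda](g).\tag{6.2.1}$$
For $L=(U\cap J^1)H^1$ and $\chi=\psi_\alpha\theta$, this coefficient is $W_\Lambda(g)$.

The function $j\mapsto W_\Lambda(jg)$ is equivariant under $L$ on the left and under $gLg^{-1}$ on the right. Functions with this equivariance form a line, so it is supported on one double coset. It is quadratic by (Q3). ∎

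**6.3. Theorem.** *Let $\pi_1,\pi_2$ be unitary, with distinct endo-classes. The summand in 5.2 Theorem is a quadratic function on $\mathcal X$, and*
$$\varepsilon(\check\pi_1\times\pi_2,\tfrac12,\psi)\equiv[\Lambda_1]\big(f_2(\beta_1)\big)\,[\Lambda_2]\big(f_1(\beta_2)\big)^{-1}\,\psi(n_1\operatorname{tr}\beta_2-n_2\operatorname{tr}\beta_1)\pmod{\boldsymbol\mu_{4p}}.$$

*Proof.* We first locate $t_1$ in $\mathbf J_1$. Apply (2.4.1) to both $\alpha_1$ and $\beta_1$. Since $\|\alpha_1-\beta_1\|_0<R$, we get $\|t_1-f_2(\beta_1)\|_0<S^{k_2}$. Therefore $t_1\in f_2(\beta_1)J^1_1$.

Moreover, $t_1$ preserves each ideal of $F[x]/(f_1)$, and acts as $f_2(\beta_1)$ on the successive quotients. So $f_2(\beta_1)^{-1}t_1$ lies in a unipotent Iwahori factor of $J_1^1$, where $[\theta_1]$ is trivial. Thus $[\Lambda_1](t_1)=[\Lambda_1](f_2(\beta_1))$. The same argument applies to $t_2$.

Consider the function $m\mapsto W_1(mt_1)$ on the group $J_1$ of the standard norm. By (5.2.1), it is left equivariant under $H_1(J_1\cap U_1)$. On $J_1\cap Q\subset J^1_1$ it is quadratic, by 6.2 Lemma. So it is quadratic on $J_1$, by (Q3). The homomorphism $[\vartheta_{\alpha_1}]$ agrees with $\psi_{\alpha_1}$ on $J_1\cap U_1$ and with $[\theta_1]$ on $J_1\cap Q$. Hence each nonzero value satisfies
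$$W_1(mt_1)\approx[\vartheta_{\alpha_1}](m)\,[\Lambda_1](t_1).$$
Since $t_2$ normalizes $J_2$ and $\vartheta_{\alpha_2}$, the corresponding statements hold for $m\mapsto W_2(t_2^{-1}m)$.

Define a function $\phi$ on the group $J$ of $V_1\oplus V_2$, using its Iwahori decomposition, by
$$\phi(\bar n\,(m_1,m_2)\,n)=W_1(m_1t_1)\,W_2(t_2^{-1}m_2).$$
It is quadratic on $J\cap P$, and left equivariant under $H(J\cap\bar N)$. So it is quadratic on $J$. Its nonzero values satisfy $\phi(j)\approx[\vartheta_\alpha](j)\,[\Lambda_1](t_1)\,[\Lambda_2](t_2)^{-1}$.

The summand is $\phi(u(X))\,\psi_\alpha(u(X))^{-1}$, where $u:\mathfrak J_{12}\to U\cap J$ is the homomorphism of 4.3. It is therefore quadratic. By 2.3 Proposition, $[\vartheta_\alpha]$ agrees with $\psi_\alpha$ on $U\cap J$. So every nonzero term is $\approx[\Lambda_1](t_1)[\Lambda_2](t_2)^{-1}$.

The constant has absolute value one at $s=\frac12$, and $\operatorname{tr}\alpha_i=\operatorname{tr}\beta_i$. The result now follows from (Q1). ∎

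The root of unity omitted here comes from the quadratic Gauss sum, and is given exactly by 5.2 Theorem. It is already present when $n_1=n_2=1$.

**6.4.** Suppose that $p$ is odd and that the $\pi_i$ are totally wild. In [6, 2.4], the type $\Lambda_i$ is induced from a character $\xi_i\odot\theta_i$ of a subgroup $\mathrm I_i$, where $\mathbf J_i=\mathrm I_iJ^1_i$ and $\mathrm I_i\cap J^1_i$ has Lagrangian image. By (6.2.1), $[\Lambda_i]$ restricts to $\xi_i\odot\theta_i$ on $\mathrm I_i$. Together with $[\theta_i]$, this determines it.

In particular, if $\theta_i$ is adapted to $\beta_i$ in the sense of [6, 2.1] and the $\xi_i$ are unitary, then
$$\varepsilon(\check\pi_1\times\pi_2,\tfrac12,\psi)\equiv\xi_1\big(f_2(\beta_1)\big)\,\xi_2\big(f_1(\beta_2)\big)^{-1}\,\psi(n_1\operatorname{tr}\beta_2-n_2\operatorname{tr}\beta_1)\pmod{\boldsymbol\mu_{4p}}.$$

**6.5.** We end with a case in which there is no sum. Put $R=\max(|\beta_1|,|\beta_2|)>1$, and suppose that every root of $f_1$ is at distance $R$ from every root of $f_2$. This holds, for example, if the depths differ. The conditions of 5.1 Lemma are then satisfied with $\gamma=0$, whatever the choice of the $\beta_i$. The standard norm is given by $\|x^j\|=R^j$.

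Write $R=q^{m/e}$ in lowest terms, and suppose that $m$ is odd. Then $R^{-1/2}\notin R^{\mathbb Z}q^{\mathbb Z}$, so $\mathcal X=0$ and
$$\varepsilon(\check\pi_1\times\pi_2,\tfrac12,\psi)=\omega_1(-1)^{n_2}\,W_1\big(f_2(\alpha_1)\big)\,W_2\big(f_1(\alpha_2)^{-1}\big)\,\psi(n_1\operatorname{tr}\beta_2-n_2\operatorname{tr}\beta_1).$$
For a simple cuspidal representation of $\mathrm{GL}_n(F)$ paired with a middle cuspidal representation of $\mathrm{GL}_{2n}(F)$, this gives the value found in [17] from the Rankin–Selberg integrals.

As a further example, take two simple cuspidal representations, of degrees $2\le n_1<n_2$. Here $f_i=x^{n_i}-a_i$ with $|a_i|=q$, and $\Lambda_i$ is a character extending $\psi_{\beta_i}$. We have
$$f_2(\beta_1)=\beta_1^{n_2}(1-a_2\beta_1^{-n_2}),\qquad f_1(\beta_2)=-a_1(1-a_1^{-1}\beta_2^{n_1}).$$
For every $p$, therefore,
$$\varepsilon(\check\pi_1\times\pi_2,s,\psi)=q^{n_2(\frac12-s)}\,\Lambda_1(-\beta_1)^{n_2}\,\omega_2(-a_1)^{-1}\cdot\begin{cases}\psi(a_2/a_1)&\text{if }n_2=n_1+1,\\1&\text{otherwise.}\end{cases}$$
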